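\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}{Condition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Spectral statistics at polynomial scales]{Smooth spectral statistics at polynomial scales near Anosov energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random perturbations of size $h^\alpha$ and correlation length $h^\beta$ of a semiclassical Schr\"odinger operator near an Anosov energy level. On surfaces, Moy proved that the smoothed counting function of a typical perturbation has GOE or GUE fluctuations in windows of width at least $h/(c|\log h|)$. We prove this for windows as small as $h^{1+c}$, in every dimension. The method also applies to operators that do not depend on $h$. Near any Anosov metric we construct random $C^r$ metrics which almost surely have a power saving in Weyl's law and, on surfaces, GOE fluctuations at polynomial scales. For $C^\infty$ metrics we obtain scales beyond every power of the logarithm.
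\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the energy levels of a generic classically chaotic system fluctuate like the eigenvalues of a large Gaussian matrix. The relevant ensemble is the orthogonal one (GOE) in the presence of time reversal symmetry, and the unitary one (GUE) in its absence. Arithmetic surfaces show that genericity is needed \cite{LS}. Berry's heuristic \cite{Berry} writes the number of levels in a window of width $\eta$ as a sum over periodic orbits of period up to $h/\eta$, and keeps only the diagonal terms of its square. Both steps are hard to justify. Outside exactly solvable cases the trace formula has been controlled only for periods $\cO(|\log h|)$, and the off-diagonal terms are exponentially more numerous than the diagonal ones.

Moy \cite{MoyA,MoyB} recently justified both steps for the random perturbations of Ingremeau and Vogel \cite{IV1}, on surfaces and for periods up to $c|\log h|$. In that range, distinct periodic orbits are separated at the scale of the perturbation. In this paper we reach periods $h^{-c}$, for which there is no such separation. We then deduce results for the Laplacian of a single metric.

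\subsection{Spectral fluctuations}
Let $M$ be a closed connected manifold of dimension $d\ge2$, and $P$ a selfadjoint elliptic semiclassical operator on $M$. For a real Schwartz function $f$, with $\widehat f(t)=\frac1{2\pi}\int e^{-itx}f(x)\,dx$, put
\[N_f(E',\eta)=\Tr f\Big(\frac{P-E'}{\eta}\Big).\]
Fix an even real $\chi\in C_c^\infty(\R)$, equal to $1$ near $0$ and supported in a small interval. The \emph{local mean} and the \emph{fluctuation} are
\[\overline N_f(E',\eta)=\int N_f(E'+hx,\eta)\widehat\chi(x)\,dx,\qquad X_f=N_f-\overline N_f.\]
Thus $\overline N_f$ is the average of $N_f$ at scale $h$. We study $X_f$ when $E'$ is uniformly distributed in $[E-\delta E,E+\delta E]$.

\subsection{Description of the random operator}
Let $\iota(x,\xi)=(x,-\xi)$. We denote by $S^m_\beta$ the class of symbols of order $m$ for which each derivative costs a factor $h^{-\beta}$.

\begin{assum}\label{c1}
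The symbol $p\in S^m(T^*M)$, $m>0$, is real and elliptic, with $p\circ\iota=p$ and $\nabla^2_\xi p>0$. One has $E>\max_xp(x,0)$, and the Hamiltonian flow $\Phi^t$ is Anosov on $\Sigma=p^{-1}(E)$.
\end{assum}

As observed in \cite{MoyB}, the inequality on $E$ follows from the other assumptions.

\begin{assum}\label{c2}
$0<\beta<\min(\alpha/2,\,2-2\alpha)$.
\end{assum}

Let $(x_j)_{j\in\mathcal J_h}$ be points of $M$ such that the balls $B(x_j,h^\beta)$ have bounded overlap. For $\omega\in[-1,1]^{\mathcal J_h}$, let $P_\omega$ be a selfadjoint pseudodifferential operator on half-densities. We assume that its Weyl symbol in each chart is $p_\omega+r_\omega$ modulo $\cO(h^\infty)$, where $p_\omega$ is a real function on $T^*M$ and $p_0=p$.

\begin{assum}\label{c3}
There are real $q_j\in S^m_\beta$, independent of $\omega$, such that, uniformly in $\omega$ and $j$:
\begin{enumerate}
\item $\partial_{\omega_j}p_\omega\in h^\alpha q_j+h^{2\alpha}S^m_\beta$, and $r_\omega,\ \partial_{\omega_j}r_\omega\in h^{2-2\beta}S^m_\beta$;
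\item $q_j$, $\partial_{\omega_j}p_\omega$ and $\partial_{\omega_j}r_\omega$ are supported above $B(x_j,h^\beta)$;
\item for some $T_0,c_0>0$ and all $z\in\Sigma$, one has $\sum_j\big|\int_0^{T_0}q_j(\Phi^sz)\,ds\big|\ge c_0$.
\end{enumerate}
\end{assum}

The $\omega_j$ are independent, with common density $\mathfrak m\in C^2_c((-1,1))$. We consider two cases. The perturbation \emph{preserves time reversal} if $p_\omega\circ\iota=p_\omega$, and we then set $\mathfrak s=2$. It \emph{breaks time reversal} if (3) also holds for the functions $q_j-q_j\circ\iota$, and we then set $\mathfrak s=1$.

\subsection{Main results}

\begin{thm}\label{thm1}
Assume Conditions \ref{c1}--\ref{c3} and one of the two cases above. There is $\mathfrak c>0$, depending on $\alpha$, $\beta$ and $p$, with the following property. Let $f$ be a real Schwartz function and let
\[h^{1+\mathfrak c}\le\eta\ll\delta E\le h\qquad\text{as }h\to0.\]
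There are events $\Omega_h'$ of probability tending to $1$ such that, for any choice of $\omega\in\Omega'_h$, the random function
\[s\longmapsto X_f(E'+s\eta,\eta),\qquad E'\text{ uniform in }[E-\delta E,E+\delta E],\]
converges in law in $C^\infty(\R)$ to the centered Gaussian field with covariance
\[K(s,s')=2\mathfrak s\int_0^\infty t|\widehat f(t)|^2\cos(t(s-s'))\,dt.\]
If $d=2$ and $P_\omega$ also satisfies the assumptions of \cite{MoyB}, one may replace $\overline N_f$ by the average of $N_f$ over $[E-\delta E,E+\delta E]$.
\end{thm}

The number $K(0,0)$ is the GOE variance when $\mathfrak s=2$ and the GUE variance when $\mathfrak s=1$. The corresponding theorems of \cite{MoyB} require $\eta\ge h/(\mathfrak c|\log h|)$, $d=2$, and $\widehat f$ compactly supported.

In the next theorem the operator does not depend on $h$. Let $c_d=(2\pi)^{-d}\operatorname{vol}(B_{\R^d}(0,1))$.

\begin{thm}\label{thm2}
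Let $g_0$ be a smooth metric on $M$ with Anosov geodesic flow, and $f$ a real Schwartz function. There are $r_0=r_0(d)$ and exponents $\mathfrak c_r>0$ with the following property. Take either
\begin{itemize}
\item an integer $r\ge r_0$ and $L(\lambda)=\lambda^c$, with $0<c\le\mathfrak c_r$, or
\item $r=\infty$ and $L(\lambda)=\exp((\log\lambda)^\theta)$, with $0<\theta<1$.
\end{itemize}
Every $C^r$ neighborhood of $g_0$ contains a random metric $g=e^\varphi g_0$, given by the series of \S\ref{s:metric}, whose Laplace eigenvalues $E_j$ almost surely satisfy the following.
\begin{enumerate}
\item $\#\{j:E_j\le\lambda^2\}=c_d\operatorname{vol}_g(M)\lambda^d+\cO\big(\lambda^{d-1}L(\lambda)^{-1/2}\big)$.
\item If $d=2$ and $\lambda$ is uniformly distributed in $[2,\lambda_{\max}]$, then
\[\sum_jf\Big(\frac{E_j-\lambda^2}{\lambda/L(\lambda)}\Big)-\frac{\operatorname{vol}_g(M)}{4\pi}\,\frac{\lambda}{L(\lambda)}\int f\]
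converges in law, as $\lambda_{\max}\to\infty$, to a centered Gaussian of variance $4\int_0^\infty t|\widehat f(t)|^2dt$.
\end{enumerate}
\end{thm}

\begin{rem}
The conjecture predicts Theorem \ref{thm1} in the whole range $h^d\ll\eta\ll h$. We do not prove this, and our exponent $\mathfrak c$ is small. The argument needs bumps $q_j$ that an orbit visits only once, and one expects few of these beyond times $h^{-(d-1)\beta}$. We also obtain no power saving for $C^\infty$ metrics.
\end{rem}

\begin{rem}
Our assumptions are stronger than those of \cite{MoyB} in three respects. Item (3) concerns all orbit segments rather than closed orbits of logarithmic period. The remainder $r_\omega$ depends locally on $\omega$. Finally, the symmetry is required of $p_\omega$ and not only of the $q_j$.
\end{rem}

\subsection{Examples}
Let $V_j\in S^0_\beta$ be nonnegative functions supported in $B(x_j,h^\beta)$, with $\sum V_j\ge c>0$. The three models of \cite{MoyB} built on these bumps satisfy Condition \ref{c3}.
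\begin{itemize}
\item The potential model $h^2\Delta+V+h^\alpha\sum\omega_jV_j$ has $q_j=V_j$ and $\mathfrak s=2$.
\item The Laplacian of $\exp(h^\alpha\sum\omega_jV_j)g$ has $q_j=-V_j|\xi|^2$ and $\mathfrak s=2$.
\item In the magnetic model, the bumps are $V_j$ times the components of $\xi$ in local frames, and $\mathfrak s=1$. Item (3) holds because $\xi$ is bounded away from $0$ and varies by $\cO(h^\beta)$ while a short arc crosses a bump.
\end{itemize}

\subsection{Related works}

\subsubsection{Spectral statistics}
The closest work is \cite{MoyB}. We follow its plan, which is to compute energy moments in $L^2(d\omega)$ from a trace formula. From \cite{IV1,MoyB} we take the idea of averaging over the bumps seen by a single orbit, and the use of convexity to control crossings on the base. GOE fluctuations are also known for random hyperbolic surfaces, when the genus tends to infinity before the window shrinks \cite{Ru,RW}. We know of no earlier proof for a fixed surface at high energy.

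\subsubsection{Weyl remainders}
For Anosov metrics the known remainder is $\cO(\lambda^{d-1}/\log\lambda)$ \cite{Be,Bo}. Canzani and Galkowski obtain logarithmic gains for predominant metrics \cite{CG2}, and record the expectation of a power saving for generic ones \cite{CG1}. Power savings for sup norms of eigenfunctions under $h$-dependent random perturbations are proved in \cite{IV2}.

\subsubsection{Long times}
Faure \cite{Fa} proved a trace formula for quantum maps up to any multiple of $|\log h|$. Lemma \ref{l:model} below is a form of the hyperbolic dispersion estimate of \cite{An,NZ} with no exponential loss. Its proof by comparison with a linear model in an anisotropic norm is in the spirit of \cite{FT}. The computation of one orbit's contribution with coherent states follows \cite{CRR}.

\subsection{Overview of the proof}
We first cut the propagator into short steps and expand it over chains of wave packets. By unitarity, chains with a large jump can be discarded. Each remaining closed chain is shadowed by one periodic orbit $\gamma$, which gives an expansion $\sum_\gamma A_\gamma+\cO(h^\infty)$ up to times $h^{-\kappa}$ (\S\ref{s:trace}). The term $A_\gamma$ equals the Gutzwiller amplitude up to a small error relative to its natural size. These errors cannot be summed in absolute value, so we keep the exact $A_\gamma$.

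Each $A_\gamma$ is an integral of products of operators, and each factor depends only on the bumps near one short arc. If a tuple of orbits visits an arc only once, averaging makes the corresponding factor small. The gains of different arcs multiply (\S\ref{s:cancel}). This produces a decay exponential in the length visited once, which is needed to beat the number of orbits.

It remains to count tuples in which almost everything is visited twice. Besides exact pairings, these include the partner orbits of Sieber and Richter \cite{SR}. We show that only exact pairings matter (\S\ref{s:count}). The count resembles that of the moment method for Wigner matrices \cite{FK}, and uses the parsing of Ziv and Lempel \cite{ZL}.

\subsection{Notation}
We write $a\lesssim b$ for $a\le Cb$. We use an $\iota$-invariant Riemannian distance on $T^*M$, and $\bar d$ is the induced distance on $\Sigma/\iota$. A closed orbit $\gamma$ is oriented and may be non-primitive. Its period, primitive period, linearized Poincar\'e map and reverse are $T_\gamma$, $T^\sharp_\gamma$, $P_\gamma$ and $\gamma^{-1}$. Since $\iota$ has no fixed point on $\Sigma$, one has $\gamma^{-1}\ne\gamma$.

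\section{Dynamical preliminaries}

\subsection{Setting}\label{s:setting}
For Theorem \ref{thm2} we need slightly more general assumptions. Fix $b\in[\beta,1/2)$. Let $S^m_{\beta,b}$ be the class in which the first two derivatives cost $h^{-\beta}$ each and the following ones $h^{-b}$ each. We allow $S^m_{\beta,b}$ in place of $S^m_\beta$ in Condition \ref{c3}. We also allow $p$ to depend on $h$. It must then be even, uniformly elliptic and bounded in $S^m_{0,b}$, and lie in a small $C^4$ neighborhood $\mathcal U$ of a fixed symbol satisfying Condition \ref{c1}. Classical $C^k$ norms are taken near $\Sigma$. This section uses only that $p\in\mathcal U$, and its constants are uniform on $\mathcal U$.

Set $\nu=\min\big(\beta,\ \alpha-2\beta,\ 1-\alpha-\beta/2,\ (1/2-b)/2\big)>0$. Then
\begin{equation}\label{e:close}
\|p_\omega-p\|_{C^1}\lesssim h^{\beta+\nu},\qquad\|p_\omega-p\|_{C^2}\lesssim h^\nu.
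\end{equation}
The longest time we consider is of order $R=h^{-\kappa}$, where $\kappa>0$ is small. The letter $\epsilon$ denotes a quantity $h^\nu R^C$, where $C$ is independent of $\kappa$ and may increase finitely many times. We take $\kappa$ so small that $\epsilon\le h^{\nu/2}$ throughout.

Fix $t_*>0$ such that $\chi=1$ on $[0,t_*]$. Fix also $\tau=T_0/n_0$, with $n_0\in\mathbf N$ so large that arcs of duration $10\tau$ project to uniformly embedded curves inside one chart. An interval $[0,t]$ is always cut into \emph{steps} at the times $t_i=i\tau$ for $i<n=\lceil t/\tau\rceil$, and $t_n=t$. We put $s_i=t_{i+1}-t_i$.

\subsection{Equidistribution}
Let $\mathfrak j^u>0$ be the infinitesimal unstable Jacobian in an adapted metric. Put $\mathfrak j=\frac12(\mathfrak j^u+\mathfrak j^u\circ\iota)$ and
\[J_t(z)=\exp\int_0^t\mathfrak j(\Phi^sz)\,ds,\qquad J_\gamma=\exp\int_\gamma\mathfrak j.\]
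The function $\mathfrak j$ is positive, H\"older and $\iota$-invariant. The flow preserves volume and $\iota$ exchanges $E_u$ and $E_s$, so $J_t(z)\asymp|\det d\Phi^t|_{E_u(z)}|$. Moreover $|\det(I-P_\gamma)|\asymp J_\gamma$, and the ratio tends to $1$ as $T_\gamma\to\infty$. We use the following standard facts \cite{BR,FH}.
\begin{itemize}
\item \emph{Shadowing.} For small $\delta$, a closed $\delta$-pseudo-orbit of duration $t\ge t_*$ stays within $\cO(t\delta)$ of a closed orbit of period $t+\cO(t\delta)$.
\item \emph{Expansivity.} There is $\delta_0>0$ such that two closed orbits with $\delta_0$-close periods, which stay $\delta_0$-close during a period, coincide up to a time shift $\cO(\delta_0)$.
\item \emph{Volume lemma.} Fix a small $\delta_1>0$. Then $J_t$ varies by a bounded factor on each Bowen ball of length $t$ and radius $\delta_1$, and $\sum_{y\in F}J_t(y)^{-1}\lesssim1$ for every $(t,\delta_1)$-separated set $F$.
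\end{itemize}
The last two facts give
\begin{equation}\label{e:local}
\sum_{t\le T_\gamma\le t+1}T_\gamma^\sharp J_\gamma^{-1}\lesssim1.
\end{equation}
For a fixed $p\in\mathcal U$, the flow is transitive and $-\mathfrak j$ has zero pressure \cite{BR}. Hence the product $\prod_{\gamma\text{ prim.}}(1-J_\gamma^{-1}e^{-sT_\gamma})^{-1}$ has a simple pole at $s=0$ \cite[Ch.~6]{PP}. Karamata's theorem, applied to its logarithmic derivative, gives the sum rule of Hannay and Ozorio de Almeida \cite{HO} in the form
\begin{equation}\label{e:sumrule}
\sum_{\gamma\text{ primitive},\ T_\gamma\le t}\frac{T_\gamma}{|\det(I-P_\gamma)|}\sim t\qquad(t\to\infty).
\end{equation}

\subsection{Perturbed orbits}
Along $\Sigma$, let $E_c$ be the symplectic orthogonal of $E_u\oplus E_s$. It is an invariant plane containing $H=H_p$. On it, $d\Phi^t$ fixes $H$ and preserves $dp$, so it is a shear of norm $\cO(1+|t|)$. We write $v=v_u+v_{cs}$ with $v_{cs}\in E_c\oplus E_s$. For $z\in\Sigma$, put $z_i=\Phi^{t_i}z$ and $\mathsf S_i=d\Phi^{s_i}(z_i)$.

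\begin{lem}\label{l:linear}
Let $t\le2R$.
\begin{enumerate}
\item If $v_{i+1}=\mathsf S_iv_i+e_i$, then $\max|v_i|\lesssim R^2(|v_0|+|v_n|+\max|e_i|)$.
\item Suppose that $t$ is a period of $z$, that $v_n=v_0$, and that the last equation has an extra term $\varsigma H$. Then
\[|\varsigma|+\max|v_i|\lesssim R^2\big(|dp(v_0)|+|\langle v_0,H\rangle|+\max|e_i|\big).\]
\end{enumerate}
\end{lem}

\begin{proof}
Solve forward for the stable component and backward for the unstable one, periodically in case (2). Both give geometric series. The quantity $dp(v_i)$ changes by $\cO(|e_i|)$ at each step, and the $H$-component changes by $\cO(|dp(v_i)|+|e_i|)$. In case (2), $\varsigma$ is minus the sum of the latter increments.
\end{proof}

\begin{lem}\label{l:persist}
Let $\tilde p$ satisfy \eqref{e:close} in place of $p_\omega$. Each closed orbit $\gamma$ with $T_\gamma\le2R$ has a unique continuation $\tilde\gamma\subset\tilde p^{-1}(E)$ which is $\cO(\epsilon h^\beta)$-close to it in position and period. One has $J_{\tilde\gamma}=J_\gamma(1+\cO(\epsilon))$. For $\tilde p=p_\omega$, the action $S_\omega(\gamma)=\oint_{\gamma_\omega}\xi\,dx$ of the continuation $\gamma_\omega$ satisfies
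\begin{equation}\label{e:action}
\partial_{\omega_j}S_\omega(\gamma)=-\int_{\gamma_\omega}\partial_{\omega_j}p_\omega\,dt.
\end{equation}
\end{lem}

\begin{proof}
We look for an orbit through points $z_i+v_i$, of period $T_\gamma+\varsigma$, with $\tilde p(z_0+v_0)=E$ and $v_0\perp H$. Drop the $dp$-component of the closing equation. The linearization for $p$ is a square system. Its inverse has norm $\cO(R^3)$ by Lemma \ref{l:linear}, because the dropped component is minus the sum of the other $dp(e_i)$. The rest of the system is $\cO(h^{\beta+\nu})$ at the origin, with Lipschitz constant $\cO(h^\nu)$ on the ball of radius $h^\beta$. The contraction principle gives a unique solution, which is $C^1$ in $\omega$. Conservation of energy restores the dropped equation.

The one-step differentials along the two orbits differ by $\cO(\epsilon)$. By the invariant cone argument, so do their unstable spaces modulo the flow direction. This gives the estimate on $J$. Formula \eqref{e:action} is the first variation of the action at fixed energy.
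\end{proof}

\subsection{Separation on the base}

\begin{lem}\label{l:cross}
Fix $C_1>0$. If two arcs of duration at most $\tau$ are at $\bar d$-distance at least $\delta\ge h^{\beta/4}$, then $\cO(\delta^{-3})$ of the points $x_j$ are within $C_1h^\beta$ of both projections.
\end{lem}

\begin{proof}
By convexity, $(x,\xi)\mapsto(x,\R\,\partial_\xi p)$ is a diffeomorphism from $\Sigma/\iota$ to $\mathbb P(TM)$. Cut each arc into $\cO(1/\delta)$ pieces of duration $c\delta$, with $c$ small. If the projections of two pieces come within $2C_1h^\beta$, their tangent lines make an angle $\gtrsim\delta$ throughout. The part of one that is $2C_1h^\beta$-close to the other then has length $\cO(h^\beta/\delta)$. It passes near $\cO(1/\delta)$ of the $x_j$.
\end{proof}

\subsection{Tuples of orbits with close encounters}\label{s:count}
In this subsection, a \emph{tuple} is a sequence $(\gamma_1,\dots,\gamma_k)$ of primitive closed orbits with periods in $[T^{1/5},T]$. We assume $T$ large in terms of $k$. No constant depends on $k$ unless this is indicated.

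Choose finitely many disjoint closed transversal disks in $\Sigma/\iota$, each of radius $3$ in its own coordinates, such that every orbit segment of duration $1$ meets one of the concentric disks of radius $1$. Let $\mathcal S(\varrho)\subset\Sigma$ be the preimage of the concentric disks of radius $\varrho$. A radius $\varrho\in[1,2]\cap T^{-2}\mathbf Z$ is \emph{admissible} for a tuple if no intersection of the tuple with $\mathcal S(3)$ is within $T^{-2}$ of $\partial\mathcal S(\varrho)$. There are $\cO(kT)$ intersections, so admissible radii exist.

Given such a radius, the \emph{vertices} are the passages of the tuple through $\mathcal S(\varrho)$. They form $k$ cycles. We denote by $z(v)$ the position of the vertex $v$, and by $v\pm1$ its neighbors. Admissibility gives a constant $C_0\ge2$ with the following property.
\begin{quote}
$(*)$ If $z(v)$ is at distance $\delta\le T^{-3}$ from $z(v')$, then $z(v\pm1)$ is within $C_0\delta$ of $z(v'\pm1)$, and the transit times differ by at most $C_0\delta$. If $z(v)$ is at distance $\delta$ from $\iota z(v')$, the same holds with $\iota z(v'\mp1)$.
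\end{quote}
We call the simultaneous shift described in $(*)$ a \emph{translation} of the pair.

Let $\theta_1$ be a large constant. A \emph{link} is a pair of distinct vertices with $\bar d(z(v),z(v'))\le T^{-\theta_1}$. A vertex is \emph{lonely} if it belongs to no link, and $\mathsf D$ is the number of lonely vertices. Two indices $i\ne i'$ form a \emph{clean pair} if $\gamma_{i'}\in\{\gamma_i,\gamma_i^{-1}\}$ and each vertex of these two cycles belongs only to the obvious link.

\begin{prop}\label{p:count}
There are $\theta_1,\theta_2$, depending only on the flow, such that for $k\ge1$ and $T\ge T(k)$,
\[\sum T^{-\theta_2\mathsf D}\prod_{i=1}^kJ_{\gamma_i}^{-1/2}\le T^{-1}.\]
The sum is over all tuples and admissible radii for which there is no clean pair.
\end{prop}

\begin{proof}
\textbf{1. Clusters.} Let $\ell=\lceil\theta_0\log T\rceil$, with $\theta_0$ to be chosen. The \emph{edges} are the translates of links by at most $\ell$ steps, and the \emph{clusters} are the connected components of the resulting graph. Their diameter for $\bar d$ is at most $\Delta=T^{2-\theta_1}C_0^\ell$. Given $\theta_0$, we choose $\theta_1$ so large that $2C_0^{5\ell}\Delta\le T^{-4}$, and that
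\[\mathfrak j(v):=\tfrac12\int_{v-1}^{v+1}\mathfrak j\,dt\]
varies by at most $T^{-2}$ on each cluster.

A vertex is \emph{big} if its cluster has at least three elements, and \emph{special} if it is big or lonely. Let $\mathsf B$ be the number of big vertices, and $\mathsf Q=\mathsf D+\mathsf B/\ell$.

A big vertex $v$ that is not lonely lies in a run of $\ell$ consecutive big vertices. Indeed, it has a link $\{v,v'\}$, and some edge joins $v$ or $v'$ to a third vertex. That edge can be translated by $\ell$ steps in at least one direction, and the link in both. The three vertices stay distinct under translation. Therefore the special vertices are covered by at most $2\mathsf Q$ arcs of $\ell$ vertices.

If $v$ is not special, its cluster is a link $\{v,v'\}$, and the translate of this link by one step is an edge. Suppose that a cycle has no special vertex. Then $v\mapsto v'$ is injective and commutes with translation, so it maps this cycle bijectively onto a cycle. By expansivity, $z(v')\in\{z(v),\iota z(v)\}$. The two cycles are distinct, because the orbit is primitive and differs from its reverse. They form a clean pair, which is excluded. So each cycle has a special vertex, and $\mathsf Q\ge k$.

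\textbf{2. Parsing.} Order the vertices cycle after cycle, reading the $i$-th cycle from some vertex $o_i$. An interval $[v,v+l)$ of this order, inside one cycle, is a \emph{copy} if it has a \emph{source} $(v',\pm)$ in the following sense. For $0\le u<l$, the vertex $v'\pm u$ precedes $v+u$, and $z(v+u)$ is within $T^{-4}$ of $z(v'+u)$ (sign $+$) or of $\iota z(v'-u)$ (sign $-$).

Read the vertices in order. If the current vertex is the first of its cluster, call it \emph{free} and go to the next one. Otherwise, mark off the longest copy starting there and continue after it. Each cluster contains at most one free vertex.

We claim that there are $\cO(\mathsf Q)$ copies. At most $k$ of them end a cycle. Let $I$ be one of the others, starting at $v$ in the $i$-th cycle, and let $v'$ be an earlier vertex in the cluster of $v$. For the source $v'$, the precedence condition can fail in only one way: $v'$ is in the same cycle, the sign is $-$, and $v'-u$ has gone past $o_i$. We distinguish three cases.
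\begin{itemize}
\item $I$ has no special vertex. The distance condition for $v'$ then holds for $u\le|I|$, so precedence must fail. Hence $I$ contains the only other element of the cluster of $o_i$. There is at most one such copy per cycle.
\item $I$ has a special vertex and $|I|\ge\ell$. At most two such copies meet a given covering arc.
\item $I$ has a special vertex and $|I|<\ell$. By $(*)$, precedence must fail again, so $I$ contains a vertex $m$ with $\dist(z(m),\iota z(o_i))\le C_0^\ell\Delta$. Split the covering arcs at the $o_i$. Suppose that three such copies meet one arc, and let $m_1<m_2$ be these vertices for the first two. The third starts at some $v\in(m_2,m_2+3\ell]$. Since $2C_0^{5\ell}\Delta\le T^{-4}$, the source $(v-m_2+m_1,+)$ extends it to length $\ell$ or to the end of the cycle. This is a contradiction.
\end{itemize}
The claim follows. The free vertices thus form $\cO(\mathsf Q)$ maximal intervals.

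\textbf{3. Coding.} Parametrize $\gamma_i$ from $o_i$. The \emph{skeleton} of the tuple records $\varrho$, the cycle and sign of the source of each copy, and the following real numbers to precision $T^{-4}$: the periods, the initial and final times of all copies and free intervals, and the initial times of the sources. There are at most $T^{Cl}$ skeletons with $\lceil\mathsf Q\rceil=l$, where $C$ is absolute.

Take $\delta_1$ much smaller than $\delta_0$, and fix a maximal $(n,\delta_1)$-separated set $F_n$ for each $n$. For each free interval, let $n$ be its recorded duration rounded up, and record a point $y\in F_n$ whose Bowen ball contains its first point.

These data determine the tuple. By $(*)$, a copy follows its source in continuous time with error $\cO(T^{-3})$. Take two tuples with the same data, and compare them at the times of the vertices of the first. At a free vertex they are $3\delta_1$-close. At a copied vertex their distance is at most their distance at its source, plus $\cO(T^{-3})$. By induction, it is always at most $3\delta_1+\cO(kT^{-2})$. Expansivity shows that the tuples are equal.

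\textbf{4. Summation.} One has $\sum_v\mathfrak j(v)=\sum_i\log J_{\gamma_i}$ and $\mathfrak j(v)\asymp1$. A cluster of size $l\ge3$ satisfies $l/2\ge1+l/6$, and a cluster of size one is a lonely vertex. Hence
\[\prod_iJ_{\gamma_i}^{-1/2}\lesssim e^{C\mathsf D-c\mathsf B}\exp\Big(-\sum_{v\text{ free}}\mathfrak j(v)\Big).\]
With $\theta_2=c\theta_0+1$, we get $T^{-\theta_2\mathsf D}e^{C\mathsf D-c\mathsf B}\le T^{-c\theta_0\mathsf Q}$. Each free interval contributes $\cO(J_n(y)^{-1})$, and its sum over $y$ is bounded by the volume lemma. The total is at most $\sum_{l\ge1}T^{C'l-c\theta_0l/2}$, with $C'$ and $c$ independent of $\theta_0$. It remains to take $\theta_0$ large.
\end{proof}

\section{A trace formula at polynomial times}\label{s:trace}

Let $U(t)=e^{-itP_\omega/h}$ and
\[Y(w)=\Tr\int w(t)e^{itE/h}U(t)\,dt.\]

\begin{prop}\label{p:trace}
Let $w$ be supported in $[t_*,R]$, with all derivatives bounded uniformly in $h$. Uniformly in $\omega$,
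\[Y(w)=\sum_\gamma A_\gamma(w)+\cO(h^\infty),\]
where $A_\gamma(w)$ is defined in \eqref{e:A}. It vanishes unless $T_\gamma$ is within $h^\beta$ of $\operatorname{supp}w$, and
\begin{equation}\label{e:gutz}
A_\gamma(w)=\frac{T_\gamma^\sharp}{|\det(I-P_\gamma)|^{1/2}}\Big(c_\gamma e^{iS_\omega(\gamma)/h}w(T_\gamma)+\cO(h^{\nu/2})\Big).
\end{equation}
The constants $c_\gamma$ do not depend on $\omega$, and satisfy $|c_\gamma|=1$ and $c_{\gamma^{-1}}=c_\gamma$.
\end{prop}

\subsection{Wave packets}
In a chart, for $\rho=(x,\xi)$ and $u\in\mathcal S(\R^d)$, put
\[\cW_\rho u(y)=h^{-d/4}e^{i\xi\cdot(y-x)/h}u\big((y-x)/\sqrt h\big).\]
Cutoffs to the chart cost $\cO(h^\infty)$ and are omitted. Let $\cT(v)$, $v\in\R^{2d}$, be the Weyl translations at unit scale. A direct computation gives
\begin{equation}\label{e:chord}
\cW_{\rho+\sqrt hv}=\exp\Big(-\frac ih\int_{[\rho,\rho+\sqrt hv]}\xi\,dx\Big)\cW_\rho\cT(v).
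\end{equation}
By Taylor's formula, a change of chart acts on the profile $u$ by a metaplectic operator, up to $\cO(\sqrt h)$. For $z\in\Sigma$, let $\cM^s_z$ be the unit-scale propagator of the quadratic Hamiltonian $\frac12\operatorname{Hess}p(\Phi^sz)$. Let $\mathcal K$ be a small compact neighborhood of $\Sigma$, and $\Phi^s_\omega$ the flow of $p_\omega$. The next lemma is the construction of \cite{CR}, adapted to our symbol class.

\begin{lem}\label{l:packet}
Let $\rho\in\mathcal K$, $0\le s\le\tau$ and $\rho_s=\Phi^s_\omega\rho$. For every $N$,
\[U(s)\cW_\rho u=e^{i\mathcal A_s/h}\cW_{\rho_s}u_s+\cO(h^N)_{L^2},\qquad\mathcal A_s=\int_0^s(\xi\cdot\dot x-p_\omega).\]
The profile $u_s$ is bounded in $\mathcal S$. It depends only on $N$, $u$ and the Taylor series of the symbol along the trajectory. If $z\in\Sigma$ and $\dist(\rho,z)\lesssim h^\beta$, then
\[U(s)\cW_\rho u=e^{i\mathcal A_s/h}\cW_{\rho_s}\cM_z^su+\cO(h^\nu)_{L^2},\]
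with a constant controlled by a fixed Schwartz seminorm of $u$.
\end{lem}

\begin{proof}
With this ansatz, the equation for $u_s$ is the unit-scale Schr\"odinger equation with Weyl symbol
\[h^{-1}\big[(p_\omega+r_\omega)(\rho_s+\sqrt hv)-p_\omega(\rho_s)-\sqrt h\,dp_\omega(\rho_s)v\big].\]
Expand in $v$. The quadratic term of $p_\omega$ is bounded. In the last case of the lemma, it is within $\cO(h^\nu)$ of that of $p$ at $\Phi^sz$. The terms of degree $l\ge3$ are $\cO(h^{(l-2)(1/2-b)})$, and the terms of degree $l\ge0$ of $r_\omega$ are $\cO(h^{\nu+l(1/2-b)})$. Taylor remainders obey the same bounds as operators on $\mathcal S$. Truncate the expansion and iterate Duhamel's formula finitely many times around the quadratic part, whose propagator is bounded on $\mathcal S$. Unitarity of $U$ controls the remainder.
\end{proof}

Leading profiles are unique, so the $\cM_z^s$ are compatible with changes of chart. They extend to a cocycle $\cM^t_z$ of metaplectic operators quantizing $d\Phi^t(z)$.

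Take finitely many charts onto $\R^d$, and subordinate real cutoffs with $\sum\chi_a^2=1$. Let $g$ be the normalized standard Gaussian. Set $\phi_{a,\rho}=\chi_a\cW_\rho g$ in the $a$-th chart, and $\phi_{a,\rho}=0$ if $\rho$ is not above this chart. Then
\[\sum_a\int|\phi_{a,\rho}\rangle\langle\phi_{a,\rho}|\,\frac{d\rho}{(2\pi h)^d}=I.\]
In any chart, $\phi_{a,\rho}=\cW_\rho(g_{a,\rho}+\cO(\sqrt h)_{\mathcal S})$ for $\rho\in\mathcal K$. Here the $g_{a,\rho}$ are multiples of Gaussians, smooth in $\rho$, with $\sum_a\|g_{a,\rho}\|^2=1$. The matrix-valued kernel
\[k_0^s(\rho',\rho)=\big(\langle\phi_{a',\rho'},U(s)\phi_{a,\rho}\rangle\big)_{a',a}\]
defines a contraction on vector-valued $L^2(d\rho/(2\pi h)^d)$.

We define a truncated kernel $k^s$, and denote its operator by $K^s$. Put $k^s(\rho',\rho)=0$ unless $\rho\in\mathcal K$ and $\dist(\rho',\Phi_\omega^s\rho)\le R\sqrt h$. Otherwise, $k^s(\rho',\rho)$ is $k^s_0(\rho',\rho)$ computed after replacing $\omega_j$ by $0$ whenever $x_j$ is more than $2h^\beta$ away from the projection of $\Phi^{[0,s]}\rho$. By \eqref{e:close}, this replacement does not change the symbol near the perturbed trajectory. Lemma \ref{l:packet} then gives, for $\rho\in\mathcal K$,
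\begin{equation}\label{e:trunc}
k^s(\cdot,\rho)-k_0^s(\cdot,\rho)=\cO(h^\infty)\quad\text{in }L^2\cap L^\infty.
\end{equation}
In particular $\|K^s\|\le1+\cO(h^\infty)$.

\subsection{Propagation along one orbit}
A \emph{chain} is a sequence $\rho_0,\dots,\rho_n$ with $\dist(\rho_{i+1},\Phi_\omega^{s_i}\rho_i)\le R\sqrt h$. Fix $z\in\Sigma$, $t\le2R$, and a chart at each $z_i$. Let $B_i$ and $B_i'$ be the balls centered at $z_i$ of radii $h^\beta$ and $R^2h^{\beta+\nu}$. Let $G_{z,t}$ be the kernel of
\[K^{s_{n-1}}1_{B_{n-1}}K^{s_{n-2}}\cdots1_{B_1}K^{s_0}.\]
For some constant $C_1$, the factor $K^{s_i}1_{B_i}$ depends only on those $\omega_j$ for which $x_j$ is within $C_1h^\beta$ of the projection of the arc from $z_i$ to $z_{i+1}$. Also, by \eqref{e:close},
\begin{equation}\label{e:diff}
d\Phi^{s_i}_\omega=\mathsf S_i+\cO(h^\nu)\quad\text{on }B_i.
\end{equation}
We write $\cM_i=\cM^{s_i}_{z_i}$.

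\begin{lem}\label{l:model}
Let $\rho_i^*$ be points within $\epsilon h^\beta$ of $z_i$, such that $\Phi_\omega^{s_i}\rho_i^*=\rho_{i+1}^*+\sqrt h\,\mathbf b_i$ with $|\mathbf b_i|\lesssim R^4$. For $i<l$, define the matrix
\[m_{l,i}(v',v)=\big(\langle\cT(v')g_{a',z_l},\ \cT(\mathbf b_{l-1})\cM_{l-1}\cdots\cT(\mathbf b_i)\cM_i\,\cT(v)g_{a,z_i}\rangle\big)_{a',a}.\]
For $|v|,|v'|\lesssim R^4$, one has $|m_{n,0}(v',v)|\lesssim J_t(z)^{-1/2}$ and
\[G_{z,t}(\rho_n^*+\sqrt hv',\rho_0^*+\sqrt hv)=e^{i(\mathcal A/h+\vartheta_0(v)-\vartheta_n(v'))}m_{n,0}(v',v)+\cO\big(\epsilon J_t(z)^{-1/2}\big).\]
Here $e^{i\vartheta_i}$ is the phase in \eqref{e:chord} at $\rho^*_i$. The number $\mathcal A$ is the action of the broken trajectory through the $\rho_i^*$, whose jumps are crossed along chords in zero time.
\end{lem}

\begin{proof}
\textbf{1.} The kernels $m_{l,i}$ compose exactly for the measure $dv/(2\pi)^d$. Let $\mathsf S=\mathsf S_{l-1}\cdots\mathsf S_i$ and $J=J_{t_l-t_i}(z_i)$. Let $y$ be the difference between $v'$ and the image of $v$ under the successive affine maps $v\mapsto\mathsf S_\bullet v+\mathbf b_\bullet$.

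The squared modulus of an entry of $m_{l,i}$ is the overlap of two Gaussian Wigner functions. So it is at most a constant times a centered Gaussian density at $y$, with covariance comparable to $I+\mathsf S\mathsf S^\top$. Compressing $I+\mathsf S^\top\mathsf S\ge I$ to $E_u$ shows that the determinant is $\gtrsim J^2$. The inverse quadratic form is comparable to
\[\min\{|y_1|^2+|y_2|^2:\ y=\mathsf Sy_1+y_2\}\gtrsim R^{-2}\big(|\mathsf S^{-1}y_u|^2+|y_{cs}|^2\big).\]
Consequently
\begin{equation}\label{e:gauss}
|m_{l,i}(v',v)|\lesssim\Gamma_{l,i}(v',v):=J^{-1/2}\exp\big(-cR^{-2}(|\mathsf S^{-1}y_u|^2+|y_{cs}|^2)\big).
\end{equation}
For a single step, we also have $|m_{i+1,i}|\lesssim e^{-c|y|^2}$.

\textbf{2.} Consider the norm $\|F\|=\int\sup_{v_u}|F|\,dv_{cs}$. Integrate $\Gamma_{l,i}$ first in $v_u$, then in $v'_{cs}$. This shows that its norm on this space, its norm from this space to $L^\infty$, and the norms of its columns are all $\cO(R^{2d}J^{-1/2})$. Hence a composition of $N$ consecutive kernels $\Gamma$ running from $0$ to $n$ is bounded pointwise by $(CR^{2d})^NJ_t(z)^{-1/2}$.

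\textbf{3.} Use the coordinates $\rho_i=\rho_i^*+\sqrt hv_i$. For $|v_i|\le R^7$, let $k_i'(v_{i+1},v_i)$ be $k^{s_i}(\rho_{i+1},\rho_i)$ stripped of the phases $\vartheta_i$, $\vartheta_{i+1}$ and of the action of the step. For $|v_i|>R^7$, let $k'_i=m_{i+1,i}1_{|y|\le R}$.

By \eqref{e:diff}, $k_i'$ is supported in $|y|\lesssim R$. By Lemma \ref{l:packet}, \eqref{e:chord} and \eqref{e:trunc}, it equals $m_{i+1,i}+\cO(\epsilon)$ for $|y|\lesssim R$. With the single-step bound, this gives $|k'_i-m_{i+1,i}|\le\epsilon\,\Gamma_{i+1,i}$ everywhere.

By Lemma \ref{l:linear}(1), every path from $v$ to $v'$ that contributes to $k'_{n-1}\cdots k'_0$ satisfies $|v_i|\lesssim R^6$. So does every chain in the balls $B_i$ with these endpoints, since the error $\cO(h^\nu|v_i|)$ from \eqref{e:diff} can be absorbed. Therefore $G_{z,t}$ equals $k'_{n-1}\cdots k'_0$ up to the stated phase.

Expand this product around $m_{n,0}$. There are at most $(CR)^N$ terms with $N\ge1$ factors $k'_i-m_{i+1,i}$. By step 2, each is at most $\epsilon^N(CR^{2d})^{2N+1}J_t(z)^{-1/2}$. Summing over $N$ proves the lemma.
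\end{proof}

Suppose that a chain in the balls $B_i$ has its endpoints in $B_0'$ and $B_n'$. By Lemma \ref{l:linear}(1), it stays within $\epsilon h^\beta$ of the $z_i$, so it can serve as the sequence $\rho_i^*$. Thus
\begin{equation}\label{e:disp}
|G_{z,t}|\lesssim J_t(z)^{-1/2}\quad\text{on }B_n'\times B_0'.
\end{equation}

\subsection{Proof of Proposition \ref{p:trace}}
\textbf{1. Localization.} We have $Y(w)=\Tr F(P_\omega)$, where $|F(x)|\le C_NR\langle(x-E)/h\rangle^{-N}$. Write this trace as the integral of $\sum_a\langle\phi_{a,\rho},F(P_\omega)\phi_{a,\rho}\rangle$. By ellipticity, the complement of $\mathcal K$ contributes $\cO(h^\infty)$. On $\mathcal K$, one has $\|(P_\omega-p_\omega(\rho))^N\phi_{a,\rho}\|\le C_Nh^{N/2}$. So we may restrict $\rho$ to
\[\mathcal E=\{|p_\omega-E|\le R\sqrt h\}.\]

Next, $\sum_a\langle\phi_{a,\rho},U(t)\phi_{a,\rho}\rangle$ is the matrix trace of $(k_0^{s_{n-1}}\cdots k_0^{s_0})(\rho,\rho)$. Chains starting in $\mathcal E$ satisfy $|p_\omega-E|\lesssim R^2\sqrt h\le h^{\beta+\nu}$, so they stay in $\mathcal K$. Replace $k_0$ by $k$ in one factor at a time, starting from the right. By \eqref{e:trunc}, the total error is $\cO(h^\infty)$. This expresses $Y(w)$ as an integral over closed chains.

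\textbf{2. Shadowing.} Such a chain is $\cO(h^{\beta+\nu})$-close to a closed $\cO(h^{\beta+\nu})$-pseudo-orbit in $\Sigma$. Hence there are a closed orbit $\gamma$ and $u\in\R/T_\gamma^\sharp\mathbf Z$ with
\[|t-T_\gamma|+\max_i\dist(\rho_i,\gamma(u+t_i))\lesssim Rh^{\beta+\nu}.\]
We normalize $u$ by asking that $\rho_0$ lie on the geodesic disk $\mathcal N_u$ of radius $h^\beta$ normal to $\gamma$ at $\gamma(u)$. By expansivity, $(\gamma,u)$ is then the only pair with $|t-T_\gamma|\le h^\beta$ and $\rho_i\in B_i$ for all $i$. The expansion of $Y(w)$ follows, with
\begin{equation}\label{e:A}
A_\gamma(w)=\int_{|t-T_\gamma|\le h^\beta}w(t)e^{itE/h}\int_{u,\ \rho\in\mathcal N_u}1_{\mathcal E}(\rho)\operatorname{tr}G_{\gamma(u),t}(\rho,\rho)\,\frac{d\rho}{(2\pi h)^d}\,dt.
\end{equation}
Here $d\rho$ is the Liouville measure pulled back to the tube $\bigsqcup_u\mathcal N_u$. Every chain contributing to \eqref{e:A} lies in the balls $B_i'$, so any $1_{B_i}$ may be replaced by $1_{B'_i}$.

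\textbf{3. Reduction to the linear model.} Fix $u$ and put $z=\gamma(u)$. Let $\rho_0^*=\rho^*_n$ be the point where $\gamma_\omega$ crosses $\mathcal N_u$, and $\rho_i^*=\Phi_\omega^{t_i}\rho_0^*$ for $i<n$. Write $t=T_{\gamma_\omega}+\sqrt h\,\varsigma$ and $\rho=\rho_0^*+\sqrt hv$. By Lemma \ref{l:linear}(2) and \eqref{e:diff}, only $|\varsigma|+|v|\lesssim R^3$ contributes.

We apply Lemma \ref{l:model} on the region $|\varsigma|+|v|\le R^4$. All $\mathbf b_i$ vanish except the last, which is $\varsigma H+\cO(\epsilon)$. In the last model kernel we may use $\varsigma H$ as the translation, the time $T_\gamma-t_{n-1}$, and the Gaussians at $z$. Indeed, this changes that kernel by $\cO(\epsilon)$ for $|v_{n-1}|\le R^7$, which step 3 of the proof of the lemma allows.

The phases $\vartheta$ cancel. The area between the last chord and the orbit is $\cO(|\sqrt h\varsigma|^3)$, so $\mathcal A+tE=S_\omega(\gamma)+\cO(h\epsilon)$. Up to $\cO(\epsilon J_\gamma^{-1/2})$, the integrand is therefore $w(T_\gamma)e^{iS_\omega(\gamma)/h}1_{\mathcal E}$ times
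\[\Xi(\varsigma,v)=\sum_a\langle\cT(v)g_{a,z},\ \cT(\varsigma H)\cM_z^{T_\gamma}\cT(v)g_{a,z}\rangle.\]
This function is invariant under translation of $v$ along $H$. Write $v=(e_0,v_\perp)$ modulo $H$, with $e_0=dp(v)$ and $v_\perp\in E_u\oplus E_s$. The measure in \eqref{e:A} becomes $(1+\cO(\epsilon))(2\pi)^{-d}d\varsigma\,du\,de_0\,dv_\perp$. The set $\mathcal E$ differs from $\{|e_0|\le R\}$ by a set of measure $\cO(\epsilon)$. By \eqref{e:gauss}, we may extend the integration in $\varsigma$ and $v_\perp$ to the whole space, at a cost $\cO(h^\infty J_\gamma^{-1/2})$.

\textbf{4. The Gaussian integral.} Take symplectic coordinates adapted to $E_c\oplus E_u\oplus E_s$. We may then work on $L^2(\R_e)\otimes L^2(\R^{d-1}_y)$, where
\[\cT(\varsigma H)=e^{-i\varsigma e},\qquad\cM_z^{T_\gamma}=e^{i\mathsf ke^2}\otimes\mathcal Q,\qquad\mathcal Q\psi(y)=c_\gamma J_\gamma^{-1/2}\psi(P_u^{-1}y).\]
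Here $\mathsf k\in\R$, $P_u=P_\gamma|_{E_u}$ and $|c_\gamma|=1$. The integral of the kernel of $\mathcal Q$ over the diagonal is
\[\operatorname{tr}^\flat\mathcal Q=c_\gamma J_\gamma^{-1/2}|\det(I-P_u^{-1})|^{-1}=c_\gamma|\det(I-P_\gamma)|^{-1/2}.\]
Integration in $\varsigma$ produces $2\pi\delta(e)$. Integration in $v_\perp$ then gives $(2\pi)^d\operatorname{tr}^\flat\mathcal Q\sum_a\|g_{a,z}(-e_0,\cdot)\|^2$. The integral of this last sum over $|e_0|\le R$ is $1+\cO(h^\infty)$.

By the cocycle property, changing $u$ conjugates $\mathcal Q$, so $c_\gamma$ does not depend on $u$. Integration in $u$ gives \eqref{e:gutz}. Finally, complex conjugation of profiles turns $\cM_z^{-t}$ into $\cM_{\iota z}^t$. So the operator attached to $\gamma^{-1}$ is the transpose of the one attached to $\gamma$, and $c_{\gamma^{-1}}=c_\gamma$. \qed

\section{Cancellations between periodic orbits}\label{s:cancel}

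Consider a tuple as in \S\ref{s:count}, with $T(k)\le T\le2R$ and an admissible radius. Cut each orbit into consecutive arcs of duration at most $\tau$, allowing an overlap of $h^\beta$ at the end. A bump $j$ \emph{meets} an arc if $B(x_j,h^\beta)$ meets its projection. It is \emph{private} to that arc if, in addition, $x_j$ is more than $C_1h^\beta$ away from the projections of all other arcs. An arc meets $\cO(h^{-\beta})$ bumps, and the integral of each $q_j$ along it is $\cO(h^\beta)$.

\begin{lem}\label{l:private}
Fix $k$ and $N$. If an arc is within time $N$ of a lonely vertex, then all but $o(h^{-\beta})$ of the bumps meeting it are private.
\end{lem}

\begin{proof}
Each point of the arc is at $\bar d$-distance at least $c_NT^{-\theta_1}$ from the rest of the tuple, apart from the points of the same orbit within time $\tau$. Otherwise, flowing both points to the lonely vertex would give it a link. The neighboring arcs of the same orbit lie with the given arc on an embedded curve, and share $\cO(1)$ bumps with it. By Lemma \ref{l:cross}, the other arcs share $\cO_N(kT^{1+3\theta_1})$ bumps with it in total. This is $o(h^{-\beta})$ for small $\kappa$.
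\end{proof}

The private bumps will be used to flip a sign. Let $\mathcal J'$ be a set of $\cO(h^{-\beta})$ indices, and $\zeta$ a vector supported on $\mathcal J'$ with entries $\cO(h^{1-\alpha})$. Since $\mathfrak m$ is nonnegative and $C^2$, the integral $\int\mathfrak m'^2/\mathfrak m$ is finite. The variables $\mathfrak m'(\omega_j)/\mathfrak m(\omega_j)$ are independent and centered. Hence the total variation distance between the laws of $\omega$ and $\omega+\zeta$ is at most
\begin{equation}\label{e:tv}
\E\Big|\sum_j\zeta_j\frac{\mathfrak m'(\omega_j)}{\mathfrak m(\omega_j)}\Big|\lesssim|\zeta|_{\ell^2}\lesssim h^{1-\alpha-\beta/2}\le h^\nu.
\end{equation}
We put $q_\zeta=h^{\alpha-1}\sum\zeta_jq_j$. This function is bounded, with gradient $\cO(h^{-\beta})$.

\begin{lem}\label{l:flip}
Let $\sigma$ be the arc of duration $\tau$ starting at $z_i$. Let $\mathcal J'$ be a set of bumps meeting $\sigma$, with $\sum_{j\in\mathcal J'}|\int_\sigma q_j|\gtrsim1$. Whatever the values of the other variables, the average of $K^\tau1_{B_i'}$ over $(\omega_j)_{j\in\mathcal J'}$ has norm $\cO(\epsilon)$.
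\end{lem}

\begin{proof}
Take $\zeta_j=ah^{1-\alpha}\operatorname{sgn}\int_\sigma q_j$, with $a=\cO(1)$ chosen so that $\int_\sigma q_\zeta=\pi$. The operator $(P_{\omega+\zeta}-P_\omega)/h$ has symbol $q_\zeta+\cO(h^\nu)$. It acts on a wave packet centered at $\rho_s$ as the scalar $q_\zeta(\rho_s)$, up to $\cO(h^\nu)$. For $\rho\in B_i'$ and $\rho_s=\Phi^s_\omega\rho$, we have $\int_0^\tau q_\zeta(\rho_s)\,ds=\pi+\cO(\epsilon)$. Lemma \ref{l:packet} and Duhamel's formula give
\[U_{\omega+\zeta}(\tau)\phi_{a,\rho}=-U_\omega(\tau)\phi_{a,\rho}+\cO(\epsilon).\]
By \eqref{e:trunc}, the kernel of $(K^\tau_{\omega+\zeta}+K^\tau_\omega)1_{B_i'}$ is $\cO(\epsilon)$. Each of its rows and columns is supported in a set of measure $\cO(R^{2d})$. By Schur's test, this operator has norm $\cO(\epsilon)$. We conclude with \eqref{e:tv}.
\end{proof}

Write $A^+=A$ and $A^-=\overline A$.

\begin{prop}\label{p:cancel}
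Let $w_1,\dots,w_k$ be as in Proposition \ref{p:trace}. If $\mathsf D\ge1$ and $h$ is small in terms of $k$, then for all choices of signs,
\[\Big|\E_\omega\prod_{i=1}^kA^\pm_{\gamma_i}(w_i)\Big|\le h^kT^{-\theta_2\mathsf D}\prod_{i=1}^kJ_{\gamma_i}^{-1/2}.\]
The required smallness of $\kappa$ does not depend on $k$.
\end{prop}

\begin{proof}
Insert \eqref{e:A} for each orbit, and fix the variables $(t,u,\rho)$ of all $k$ integrals. They range over a deterministic set of measure at most $h^{-Ck}$. Each orbit is now cut into steps. Call a full step \emph{active} if $\sum_j|\int q_j|\ge c_0/n_0$ along it. By Condition \ref{c3}(3), any $n_0$ consecutive full steps include an active one.

Let $N$ be large in terms of $k$. We can select $l\ge\max(1,\mathsf D/(C_2N))$ blocks of $n_0N$ consecutive steps, each within time $\cO(N)$ of a lonely vertex, where $C_2$ depends only on the flow and on $T_0$. We choose them pairwise non-adjacent, and avoiding the first and last step of each orbit. In the blocks and at their ends, replace $B_i$ by $B_i'$.

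By Lemma \ref{l:private}, the private bumps of each active step in a block satisfy the assumption of Lemma \ref{l:flip}. These sets of bumps are disjoint. No other factor depends on them, and neither do the indicators $1_{\mathcal E}$. So averaging over these variables replaces each such step by its own average. Each block then has norm at most $C_Nh^{\nu N/2}$, and its Jacobian is at most $C_N$.

The remaining steps form $k+l$ segments, with both ends in balls $B'_i$. By \eqref{e:disp}, each has operator norm at most $h^{-C}J^{-1/2}$, where $J$ is its Jacobian. The same bound holds for the $L^2$ norms of the rows and columns of its kernel. The expectation is therefore at most
\[h^{-C(k+l)}\big(C_Nh^{\nu N/2}\big)^l\prod_iJ_{\gamma_i}^{-1/2},\]
with $C$ independent of $N$ and $k$. For large $N$ and small $h$, the prefactor is at most $h^{k+\nu Nl/4}\le h^{k+\nu\mathsf D/(4C_2)}$. It suffices to take $\kappa\theta_2<\nu/(4C_2)$.
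\end{proof}

\section{Moments of the oscillating part}

Let $4\le L\le\sqrt R$ and $\overline w(t)=L^{-1}(1+t/L)^{-3}$. A \emph{weight of scale $L$} is a smooth function supported in $[\sqrt L,L^2]$ with $|w^{(l)}|\le C_l\overline w$ for all $l\ge0$. For such weights and $|\mu|\le3$, set
\[Z_w(\mu)=2\operatorname{Re}\sum_{\gamma\text{ primitive}}A_\gamma(we^{i\mu t}),\qquad
\mathcal C(w,w')=2\mathfrak s\operatorname{Re}\sum_{\gamma\text{ primitive}}\frac{T_\gamma^2\,w(T_\gamma)\overline{w'(T_\gamma)}}{|\det(I-P_\gamma)|}.\]
Let $\operatorname{Wick}(w_1,\dots,w_k)$ be the sum, over perfect matchings of $\{1,\dots,k\}$, of the products of the $\mathcal C(w_i,w_{i'})$. Let $\E_\mu$ denote the average over an interval of length $\Lambda/L$ in $[-3,3]$, where $\Lambda\ge1$.

\begin{prop}\label{p:moments}
For weights of scale $L$, one has
\begin{align}
\E_\omega\Big|\E_\mu\prod_{i=1}^kZ_{w_i}(\mu)-\operatorname{Wick}(w_1,\dots,w_k)\Big|^2&\le C_k\Lambda^{-1/2},\label{e:m1}\\
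\E_\mu\big|2\operatorname{Re}Y(we^{i\mu t})-Z_w(\mu)\big|^2&\lesssim\Lambda^{-1/2},\label{e:m2}\\
\E_\omega\big|2\operatorname{Re}Y(we^{i\mu t})\big|^2&\lesssim1\qquad(|\mu|\le3).\label{e:m3}
\end{align}
\end{prop}

\begin{proof}
For bounded $L$, this follows from Proposition \ref{p:trace}. So we assume $L$ large in terms of $k$, and put $T=2L^2$. All the orbits involved have periods in $[T^{1/5},T]$.

Let $\mathsf a_\gamma=T_\gamma^\sharp\overline w(T_\gamma)J_\gamma^{-1/2}\le J_\gamma^{-1/2}$. For small $\kappa$, \eqref{e:gutz} shows that $|A_\gamma|\lesssim\mathsf a_\gamma$, and that the error in \eqref{e:gutz} is $\cO(\mathsf a_\gamma/L)$.

By \eqref{e:local}, the measure $\mathfrak n=\sum\mathsf a_\gamma^2\delta_{T_\gamma}$ has mass $\cO(1)$, and gives mass $\cO(1/L)$ to unit intervals. Any such measure satisfies
\begin{equation}\label{e:sinc}
\sup_{x\in\R}\int\min\Big(1,\frac L{\Lambda|t-x|}\Big)\,d\mathfrak n(t)\lesssim\Lambda^{-1/2},
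\end{equation}
as one sees by splitting at $|t-x|=L\Lambda^{-1/2}$. We will combine this with $|\E_\mu e^{i\mu x}|\lesssim\min(1,L/(\Lambda|x|))$.

\textbf{1. Repetitions.} By \eqref{e:local}, the third and higher powers of primitive orbits contribute $\cO(1/L)$ in absolute value. Up to $\cO(1/L)$, the squares contribute a sum $\sum_\gamma a_\gamma e^{2i\mu T_\gamma}$ over primitive $\gamma$, with $|a_\gamma|\lesssim T_\gamma\overline w(2T_\gamma)J_\gamma^{-1}$. The measure $\sum|a_\gamma|\delta_{T_\gamma}$ has the two properties above. So this sum is bounded, and its mean square in $\mu$ is $\cO(\Lambda^{-1/2})$. This proves \eqref{e:m2}.

\textbf{2. Tuples that are not clean.} Expand $\E_\omega\prod_{i\le k}Z_{w_i}(\mu_i)$ over tuples and signs, choosing an admissible radius for each tuple. Call a tuple \emph{clean} if it is a union of clean pairs. By Proposition \ref{p:cancel}, and by \eqref{e:gutz} when $\mathsf D=0$, each term is at most $C_kT^{-\theta_2\mathsf D}\prod\mathsf a_{\gamma_i}$.

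Remove the clean pairs from a tuple that is not clean. What remains is nonempty, has no clean pair, and has the same $\mathsf D$. Summing over each removed pair costs $\sum\mathsf a_\gamma^2\lesssim1$. Proposition \ref{p:count} therefore gives
\begin{equation}\label{e:unclean}
\sum_{\text{not clean}}T^{-\theta_2\mathsf D}\prod_i\mathsf a_{\gamma_i}\le C_kT^{-1}.
\end{equation}
The clean tuples contribute $\cO_k(1)$ in absolute value. With step 1, the case $k=2$ proves \eqref{e:m3}.

\textbf{3. The energy average.} Split the indices into two groups, the second possibly empty. Give the groups independent variables $\mu$ and $\mu'$. Expanding the square in \eqref{e:m1}, we see that it suffices to prove the following: the average of $\prod Z_{w_i}$ over $\omega,\mu,\mu'$ is the product of the Wick sums of the two groups, up to $\cO_k(\Lambda^{-1/2})$.

By step 2, we may keep only clean tuples. In these, we may replace each $A_\gamma$ by its main term, at a cost $\cO_k(1/L)$. Suppose that some pair, carrying the orbit $\gamma$, has two equal signs or joins the two groups. Then the coefficient of $\mu$ or $\mu'$ in the phase is a nonzero integer multiple of $T_\gamma$, plus terms depending on the other pairs. Average in $\mu,\mu'$ and sum over $\gamma$ first. By \eqref{e:sinc}, these terms contribute $\cO_k(\Lambda^{-1/2})$.

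In the other terms, each pair lies in one group and has opposite signs. It contributes
\[\frac{T_\gamma^2\,w_i(T_\gamma)\overline{w_{i'}(T_\gamma)}}{|\det(I-P_\gamma)|}\]
if its two orbits are equal. If they are reverses of each other, there is an extra factor $e^{i(S_\omega(\gamma)-S_\omega(\gamma^{-1}))/h}$.

\textbf{4. Time reversal.} If $\mathfrak s=2$, the extra factor is $1$. Let $\mathfrak s=1$, and suppose that the tuple contains a pair $\{\gamma,\gamma^{-1}\}$. After deleting $\gamma^{-1}$, all vertices of $\gamma$ are lonely. By assumption and by Lemma \ref{l:private}, some arc $\sigma$ of $\gamma$ has private bumps with $\sum|\int_\sigma(q_j-q_j\circ\iota)|\gtrsim1$.

Choose $\zeta$ on these bumps with $\int_\sigma(q_\zeta-q_\zeta\circ\iota)=\pi$. By Lemma \ref{l:persist}, the shift $\omega\mapsto\omega+\zeta$ multiplies the factor of this pair by $-1+\cO(\epsilon)$, and does not change the other pairs. By \eqref{e:tv}, the expectation of the product of the phases is $\cO(\epsilon)$. So such tuples contribute $\cO_k(\epsilon)$.

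In both cases, each pair is left with $\mathfrak s$ choices of relative orientation and two choices of signs. Finally, we drop the requirement that the tuple be clean. A tuple made of pairs has $\mathsf D=0$, so by \eqref{e:unclean} this costs $\cO_k(1/T)$. The sum now factorizes into the product of the two Wick sums.
\end{proof}

\section{Convergence to a Gaussian random field}

Put $\mathfrak c=\kappa/5$ and $\eta=h/L$, with $1\le L\le h^{-\mathfrak c}$. By Fourier inversion,
\[X_f(E+h\mu,\eta)=2\operatorname{Re}Y(we^{i\mu t}),\qquad w(t)=L^{-1}\widehat f(-t/L)(1-\chi(t))1_{t>0}.\]
Cut $w$ smoothly into dyadic pieces supported in $[L'/2,2L']$. Let $w_f$ be the sum of the pieces supported in $[\sqrt L,L^2]$. For $L\ge4$, it is a weight of scale $L$.

\begin{lem}\label{l:dyadic}
For $|\mu|\le3$, the norm of $X_f(E+h\mu,\eta)$ in $L^2(d\omega)$ is bounded by a Schwartz seminorm of $f$. Moreover, for $L\ge4$,
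\[\E_\omega\E_\mu\big|X_f(E+h\mu,\eta)-Z_{w_f}(\mu)\big|^2\le C_f\Lambda^{-1/2}.\]
\end{lem}

\begin{proof}
A piece with $4\le L'\le\sqrt R$ is $(L'/L)(1+L'/L)^{-3}$ times a weight of scale $L'$, so \eqref{e:m3} applies to it. The pieces with $L'<4$ contribute $\cO(1/L)$ by Proposition \ref{p:trace}. The sum of the pieces with $L'>\sqrt R$ is $\cO(h^\infty)$ in $\mathcal S$, because $L\le R^{1/5}$. Its contribution is $\cO(h^\infty)$ by the polynomial bound on the number of eigenvalues.

Summing over $L'$ gives the first claim. The pieces not included in $w_f$ contribute $\cO(L^{-1/2})$ in $L^2(d\omega)$. With \eqref{e:m2}, this gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\Lambda=2\delta E/\eta$ and $L$ tend to infinity. We have $X_f(E'+s\eta,\eta)=X_{f_s}(E',\eta)$, with $f_s=f(\cdot-s)$. By \eqref{e:local} and \eqref{e:sumrule}, $\mathcal C(w_{f_s},w_{f_{s'}})$ tends to $K(s,s')$.

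Pick $\omega$ at random, and two independent energies $E'_1,E'_2$. By \eqref{e:m1}, the joint moments of the $Z_{w_{f_s}}$ at these two energies converge to those of two independent copies of the Gaussian field $\mathfrak f$ with covariance $K$. By the method of moments and Lemma \ref{l:dyadic}, the finite-dimensional laws of the two random functions $X_f(E'_i+\cdot\,\eta,\eta)$ converge jointly to those of the two copies.

Apply Lemma \ref{l:dyadic} to the derivatives of $f_s$. It bounds the expected $H^l$ norms of these random functions on every compact interval. By Sobolev embedding they are tight, so they converge jointly in $C^\infty(\R)^2$. It follows that for each bounded continuous functional $F$,
\[\E_\omega\big|\E_{E'}F\big(X_f(E'+\cdot\,\eta,\eta)\big)-\E F(\mathfrak f)\big|^2\longrightarrow0.\]
A countable convergence-determining family of functionals, together with Markov's inequality, gives the events $\Omega'_h$.

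For the last assertion we use \cite[Theorem 1.1]{MoyA} at bounded times, with $d=2$. It states that
\[\Tr G\big((P_\omega-E)/h\big)=C_\omega h^{-1}\widehat G(0)+\cO(1)\]
for $\widehat G$ in a bounded subset of $C^\infty_c(\operatorname{supp}\chi)$, with $C_\omega$ independent of $G$. Take $\widehat G(t)=\widehat f(t/L)\chi(t)e^{-i\mu t}$, and then its $\mu$-derivatives. We find that $\overline N_f(E+h\mu,\eta)$ is constant in $\mu$ up to $\cO(1/L)$ in $C^\infty([-2,2])$. Also, $\E_{E'}X_f\to0$ in probability, by Lemma \ref{l:dyadic} and \eqref{e:m1} with $k=1$. So the two centerings are equivalent.
\end{proof}

\section{Individual metrics}\label{s:metric}

\subsection{The random series}
For each $i\ge1$, take a nonnegative partition of unity $(\psi_{i,j})_j$ on $M$ with $|\partial^a\psi_{i,j}|\le C_a2^{i|a|}$. We ask that $\psi_{i,j}$ be supported in $B(x_{i,j},2^{-i})$, and that the centers be $c2^{-i}$-separated. For finite $r$, set
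\begin{equation}\label{e:series}
\varphi=\varepsilon_r\sum_{i\ge1}2^{-i(r+1)}\sum_j\omega_{i,j}\psi_{i,j},
\end{equation}
where the $\omega_{i,j}$ are independent with density $\mathfrak m$. We choose $\varepsilon_r>0$ so small that $g=e^\varphi g_0$ lies in the given $C^r$ neighborhood, and that the Hamiltonians of all its partial sums lie in $\mathcal U$. The case $r=\infty$ is treated in \S\ref{s:smooth}.

Let $h=1/n$ with $n$ a large integer, and $E=1$. Let $g_h$ be obtained by removing the layers with $2^{-i}<h^{1/3}$. If $r_0\ge3d+9$, the min-max principle shows that this multiplies each eigenvalue by $1+\cO(h^{d+3})$. This is negligible in everything below, so we work with $P=h^2\Delta_{g_h}$.

Take $\alpha=1/2$, $\beta=1/(2r+2)$ and $b=1/3$. Let $i$ satisfy $2^{-i}\le h^\beta<2^{1-i}$. The $i$-th layer has amplitude $\asymp h^\alpha$. Condition on all other layers, and let $p$ be the Hamiltonian of $g_h$ with the $i$-th layer removed. We are then in the setting of \S\ref{s:setting}, uniformly in the conditioning. Here $\mathfrak s=2$, and $q_j$ is $-\psi_{i,j}p$ times a positive constant bounded above and below. We take for $\mathfrak c_r<1/5$ an exponent smaller than the resulting $\mathfrak c$, and write $L=L(n)$.

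We also need the classical short-time trace formula \cite[Ch.~10]{DS}. For $E'$ near $1$ and $\widehat G$ in a bounded subset of $C^\infty_c(\operatorname{supp}\chi)$,
\begin{equation}\label{e:short1}
\Tr G\Big(\frac{P-E'}h\Big)=\frac d2c_d\operatorname{vol}_g(M)E'^{\,d/2-1}h^{1-d}\int G+\cO(h^{2-d}).
\end{equation}
If $G$ is also even with integral $1$, and $\Theta(x)=\int_x^\infty G$, then
\begin{equation}\label{e:short2}
\Tr\Theta\Big(\frac{P-E'}h\Big)=c_d\operatorname{vol}_g(M)E'^{\,d/2}h^{-d}+\cO(h^{2-d}).
\end{equation}
These remainders come from a parametrix of finite order, so they involve finitely many derivatives of the metric. We take $r_0$ larger than this number. They are then uniform for the metrics $g_h$.

\subsection{The Weyl remainder}
Let $\psi\ge0$ be an even Schwartz function of integral $1$, with $\widehat\psi$ supported where $\chi=1$. Put $\Theta(x)=\int_x^\infty\psi$. For this part, round $L$ down to a power of $2$.

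The function $\Theta(2x)-\Theta(x)$ is Schwartz, and $X_\Theta(E',h)=0$. Telescoping over the scales $h2^{-l}$ and applying Lemma \ref{l:dyadic}, we get
\[\E|X_\Theta(1+h\mu,h/L)|^2\lesssim(\log L)^2\qquad(|\mu|\le3).\]
Consider a grid of values of $\mu$ with mesh $1/L$. The probability that $|X_\Theta|>h^{-3/4}$ somewhere on the grid is $\cO(n^{-3/2}L\log^2L)$. This is summable in $n$, so almost surely it happens for only finitely many $n$. The local mean $\overline N_\Theta$ is given by \eqref{e:short2}, with $\widehat G=\widehat\psi(\cdot/L)\chi$.

The function $N_\Theta$ is nondecreasing in the energy. By \eqref{e:short1}, windows of length $h$ near $1$ contain $\cO(h^{1-d})$ eigenvalues. Since $\psi$ decays rapidly, the number of eigenvalues of $P$ below $E'$ lies between the two values $N_\Theta(E'\pm hL^{-1/2},h/L)$, up to $\cO(h^{1-d}/L)$. Compare these with the neighboring grid points. We obtain the Weyl law with remainder $\cO(h^{1-d}L^{-1/2})$ for $h^2\lambda^2=E'$ and all $\lambda\in[n,n+1]$. This proves Theorem \ref{thm2}(1).

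\subsection{Gaussian fluctuations}
Let $d=2$, and write $\lambda^2=n^2+n\mu$. If $\mu$ is uniform in $[0,2]$, the law of $\lambda$ is within $\cO(1/n)$ in total variation of the uniform law on $[n,n+1]$.

Put $f_\lambda(x)=f\big(x\,nL(\lambda)/(\lambda L)\big)$, so that $f_\lambda-f=\cO(h)$ in $\mathcal S$. By \eqref{e:short1}, the quantity in Theorem \ref{thm2}(2) equals $X_{f_\lambda}(1+h\mu,h/L)+\cO(1/L)$. Write it as $Z_n(\mu)+e_n(\mu)$, where $Z_n=Z_{w_f}$, and put $\sigma_n^2=\mathcal C(w_f,w_f)$. Let $m_k$ be the standard Gaussian moments. Proposition \ref{p:moments} and Lemma \ref{l:dyadic}, with $\Lambda=2L$, give
\begin{equation}\label{e:as}
\E\Big[\big|\E_\mu Z_n^k-m_k\sigma_n^k\big|^2+\E_\mu|e_n|^2\Big]\le C_{r,k}L(n)^{-1/2}.
\end{equation}
The series $\sum n^{-1}L(n)^{-1/2}$ converges. By Kronecker's lemma, the Ces\`aro means in $n$ of the bracket tend to $0$ almost surely, for every $k$.

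The Hamiltonian $p_g$ of $g$ lies in $\mathcal U$, and satisfies \eqref{e:close} relative to $p$. Applying Lemma \ref{l:persist} in both directions gives a bijection between their primitive orbits in the relevant range of periods. So $\sigma_n^2$ differs by $o(1)$ from the same sum for the flow of $p_g$. That flow does not depend on $n$, and \eqref{e:sumrule} gives $\sigma_n^2\to4\int_0^\infty t|\widehat f|^2dt$.

Now pick $n$ uniformly up to $\lambda_{\max}$, and $\mu$ uniformly in $[0,2]$. For almost every metric, the moments of $Z_n(\mu)$ converge to the Gaussian ones, and $e_n(\mu)$ tends to $0$ in probability. This proves Theorem \ref{thm2}(2) for finite $r$.

\subsection{Smooth metrics}\label{s:smooth}
For $r=\infty$, let $\varphi$ be the sum over all large $r$ of independent copies of \eqref{e:series}, the $r$-th copy being restricted to the layers $i\le i_r$. Choose $\varepsilon_r$ to decrease so fast that, whatever the $i_r$, the $r$-th copy has $C^r$ norm at most $2^{-r}$. Then $g$ is smooth. It lies in the given neighborhood if the sum starts at a large enough $r$.

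We may run the argument above using a layer of the $r$-th copy, and conditioning on everything else. Its constants depend on $r$, but not on the sequence $(i_r)$. Since $L(n)=n^{o(1)}$, we can choose an increasing sequence $n_r$ such that, for $n\ge n_r$, the argument with index $r$ applies, and its constants for moments of order $k\le r$ are at most $L(n)^{1/4}$. We then take $i_r$ so large that the layers needed for $n_r\le n<n_{r+1}$ are present.

For each $k$, the right side of \eqref{e:as} is now at most $L(n)^{-1/4}$ for large $n$. The series $\sum n^{-1}L(n)^{-1/4}$ still converges, and so does $\sum n^{-3/2}L(n)^2$. The errors in \eqref{e:short1} and \eqref{e:short2} do not depend on $r$. Both proofs therefore go through, and Theorem \ref{thm2} follows. \qed

\end{document}
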